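\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}
\newcommand{\cD}{\mathcal D}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\wt}{\widetilde}
\newcommand{\irr}{\mathbf 1_{\rm irr}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{\sc Large deviations for the local circular law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N\times N$ matrices whose entries are i.i.d.\ complex variables with a smooth density. We prove that in the bulk, on every scale $N^{-1/2+\e}\le r\ll1$, the eigenvalues obey the large deviation principle of the two-dimensional Coulomb gas. The speed is $N^2r^4$ and the rate function is the electrostatic energy, whatever the law of the entries. In particular, a disc of radius $r$ contains no eigenvalue with probability $\exp(-(\frac14+o(1))N^2r^4)$. Only the first two moments are required to be those of a Gaussian. The main step is a sharp subharmonicity property of correlation functions whose order grows with $N$.
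\end{abstract}

\section{Introduction and main result}

The eigenvalues of a large matrix with independent centered entries of variance $1/N$ spread uniformly over the unit disc. For complex Gaussian entries, Ginibre \cite{Gin} derived this from the joint density, which is proportional to
\begin{equation}\label{gin}
\prod_{i<j}|\lambda_i-\lambda_j|^2\,e^{-N\sum_i|\lambda_i|^2}.
\end{equation}
This is the Gibbs measure of a Coulomb gas in a uniform background. For other entries there is no such formula. The circular law was proved for them through Girko's Hermitization \cite{Gir}, in a series of works leading from \cite{Bai} to \cite{TVK}.

Bourgade, Yau and Yin \cite{BYY} and Yin \cite{Yin} showed that the law persists on all scales $r\ge N^{-1/2+\e}$, with probability $1-N^{-D}$ for any $D$; see also \cite{TV,AEK,GNT}. Much of the typical behavior predicted by \eqref{gin} has since been proved to be universal. This includes the local correlation functions \cite{CESe,MO,Osm}, the Gaussian fluctuations \cite{CES,CESm}, hyperuniformity \cite{CEK} and multiplicative chaos \cite{CL}.

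The density \eqref{gin} also describes rare events. The probability of a charge distribution is governed by its electrostatic energy \cite{HP,BAZ}. For example, a hole of radius $r$ has probability $\exp(-(\frac14+o(1))N^2r^4)$; see \cite{GHS,For,JLM,Shi} and, for other shapes, \cite{AR}. These results rest on the explicit density. For non-Gaussian entries, Han \cite{Han} recently bounded the lower deviations of the spectral radius with an exponent of order $N^2$. Exact exponents are another matter. The events in question have probabilities as small as $e^{-N^{2-o(1)}}$, far below the errors in the usual comparison arguments. In this paper we show that the Coulomb gas description of these events is universal on all mesoscopic scales.

More precisely, let $X=N^{-1/2}(\xi_{ij})$, where the $\xi_{ij}$ are independent copies of a complex random variable $\xi$ with
\begin{equation}\label{A1}
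\E\xi=\E\xi^2=0,\qquad \E|\xi|^2=1 .
\end{equation}
We assume that
\begin{equation}\label{A2}
\begin{gathered}
\xi\text{ has a density }e^{-\Phi}\text{, where }\Phi\text{ is smooth with bounded Hessian,}\\
\text{and the law of }\xi\text{ satisfies a logarithmic Sobolev inequality.}
\end{gathered}
\end{equation}
The last condition holds if $\Phi$ is uniformly convex outside a compact set. Any bounded variable plus an independent Gaussian of fixed, arbitrarily small variance satisfies \eqref{A2} \cite{BGMZ}. The third and fourth moments are unrestricted.

Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $X$. Given $z_0\in\C$ and $r=r_N$, define
\[
k:=Nr^2,\qquad \mu_N:=\frac1k\sum_{i=1}^N\delta_{(\lambda_i-z_0)/r},\qquad \mu_0:=\frac1\pi\rd A,
\]
where $\mathrm dA$ is Lebesgue measure. The local circular law says that $\mu_N\to\mu_0$ in the bulk. Writing $\|\nabla f\|$ for the $L^2$ norm, we set, for a Radon measure $\mu\ge0$ on $\C$,
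\[
I(\mu):=\sup_{f\in C_c^\infty(\C)}\Big(\int f\rd(\mu-\mu_0)-\frac1{8\pi}\|\nabla f\|^2\Big).
\]
This is the electrostatic energy of $\mu-\mu_0$. It is finite exactly when $\mu=\mu_0+\Delta h$ with $\nabla h\in L^2$, and then $I(\mu)=2\pi\|\nabla h\|^2$.

\begin{theorem}\label{main}
Assume \eqref{A1} and \eqref{A2}. Fix $|z_0|<1$ and $\e>0$, and let $r\to0$ with $r\ge N^{-1/2+\e}$. Then $\mu_N$ satisfies the large deviation principle in the vague topology, with speed $N^2r^4$ and good rate function $I$. That is, for closed $\mathcal F$ and open $\mathcal G$,
\[
\limsup_{N\to\infty}\frac{\log\P(\mu_N\in\mathcal F)}{N^2r^4}\le-\inf_{\mathcal F}I,\qquad
\liminf_{N\to\infty}\frac{\log\P(\mu_N\in\mathcal G)}{N^2r^4}\ge-\inf_{\mathcal G}I .
\]
\end{theorem}

\begin{corollary}\label{hole}
Under the same assumptions, let $O$ be a bounded open set with smooth boundary. Let $w_O$ solve $-\Delta w_O=1$ in $O$ with zero boundary values. Then
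\[
\lim_{N\to\infty}\frac{\log\P(X\text{ has no eigenvalue in }z_0+rO)}{N^2r^4}=-\frac2\pi\int_Ow_O\rd A .
\]
For the unit disc the limit is $-1/4$.
\end{corollary}

Remark: The scale $r$ may tend to zero arbitrarily slowly. Universality is not to be expected for $r\sim1$, where already the variance of linear statistics depends on the fourth cumulant \cite{CES}. Our proof uses the smoothness of the density in an essential way. It does not cover discrete entries, real entries or the edge $|z_0|=1$.

In the next section we reduce the theorem to two lemmas and explain the strategy.

\section{Proof of Theorem \ref{main}}

Constants $C,c>0$ depend only on $z_0$, $\e$ and the law of $\xi$, unless indicated, and $N$ is large. We write $D(t)$ and $B(t)$ for the discs of radius $t$ around $z_0$ and $0$, and $\av_D$ for the average over $D$.

Let $p$ be the density of $X$. By \eqref{A2}, for some constant $K$,
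\begin{equation}\label{semi}
\log p(X)+KN\|X\|_{\rm HS}^2\quad\text{is convex.}
\end{equation}
Integrals of log-convex functions are log-convex, so marginals inherit this property. Comparison with a tangent Gaussian then shows that the projection of $(\xi_{ij})$ on any $d$-dimensional complex subspace has density at most $C^d$. The same comparison and the sub-Gaussian tails of $\xi$ show that $p$ has Gaussian decay.

Let $\rho_m$ be the $m$-point correlation function of the eigenvalues, so that $\int\rho_m\le N^m$. Put $\cD(\bz):=\prod_{i<j}|z_i-z_j|^2$. The partial Schur decomposition \cite[Section 4]{MO} gives $\rho_m=\cD W_m$, where
\begin{equation}\label{schur}
W_m(\bz)=c_{N,m}\int p\Big(U\begin{pmatrix}\diag(\bz)+T&T'\\0&X'\end{pmatrix}U^*\Big)\prod_{i=1}^m|\det(X'-z_i)|^2\rd U\rd T\rd T'\rd X'.
\end{equation}
Here $U$ is Haar unitary, $T$ is strictly upper triangular, and $T,T',X'$ carry Lebesgue measure. The function $W_m$ is continuous and symmetric. By \eqref{semi},
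\begin{equation}\label{WN}
\log W_N(\bz)+KN|\bz|^2\quad\text{is convex.}
\end{equation}

Our first lemma is a local circular law whose tail bound is off by one logarithm. Define
\[
u(z):=\log|\det(X-z)|-\tfrac N2(|z|^2-1),\qquad c_0:=\tfrac12(1-|z_0|).
\]
For compactly supported $f$ with bounded Laplacian,
\begin{equation}\label{girko}
\sum_if(\lambda_i)-\frac N\pi\int f\rd A=\frac1{2\pi}\int u\,\Delta f\rd A .
\end{equation}

\begin{lemma}\label{apriori}
Let $1\le m\le cN$, $L=\log(N/m)$ and $\sqrt{m/N}\le t\le c_0$. Then
\[
\P\big(\av_{D(t)}|u|>CmL\big)\le Ce^{-m^2L}.
\]
\end{lemma}

To state the main lemma we fix the parameters
\[
\eta:=r^\gamma,\qquad R:=r\eta^{-1/20},\qquad \fe:=\exp(-N^2\eta^{65}),
\]
where $\gamma=\gamma(\e)>0$ is so small that $R\le\eta^{40}$ and $\eta^{-100}\le k$. Note that $\fe$ is superexponentially small at speed $k^2$.

\begin{lemma}\label{key}
For $1\le m\le5NR^2$, the function
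\[
\log\big(W_m(\bz)+\fe\big)+N(1+C\eta^{1/3})\sum_{i=1}^m|z_i-z_0|^2
\]
is subharmonic in each variable on $D(4R)^m$.
\end{lemma}

\subsection{Basic strategy}

In the Gaussian case $e^{N|\bz|^2}W_m$ is a sum of squared moduli of polynomials. Lemma \ref{key} says that the resulting subharmonicity survives for general entries, with asymptotically the same constant $N$. It lets us spread eigenvalues out at exactly the Coulomb cost. The use of subharmonicity to bound densities is borrowed from work on Laughlin states and Coulomb gases \cite{LRY,Tho}. On its own it detects only an excess of eigenvalues. To detect a deficit we add to the test function a large logarithmic cutoff of small energy, and control this cutoff by Lemma \ref{apriori}.

With $KN$ in place of $N$, Lemma \ref{key} would follow at once from \eqref{semi} and \eqref{schur}, by moving a diagonal entry. To get the sharp constant we move an eigenvalue together with its eigenvector. Since $X$ is far from normal, the matrix then needs to move only by a relative amount $\eta^{1/2}$, and the law of the entries drops out. The price is a Jacobian term, which we compute by a curvature formula of the kind used by Berndtsson \cite{Ber}. It involves one quadratic form in the eigenvector. In Section \ref{sec4} we bound this form, conditionally on the positions of all $m$ eigenvalues, by a second integration by parts.

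\subsection{Sweeping}

Let $\rho_m^+:=\cD\cdot(W_m+\fe)$, and let $\varrho_\ell$ be the uniform probability measure on $B(\ell)$. For a tuple $\bz$, write $\mu_\bz:=k^{-1}\sum_i\delta_{(z_i-z_0)/r}$.

\begin{lemma}\label{sweep}
Let $m\le5NR^2$, $\bz\in D(R)^m$, $k^{-1/2}\le\ell\le1$ and $\nu=\mu_\bz*\varrho_\ell$. Let $h\in H^1_0(B(2R/r))$ be nonnegative, and suppose that $\nu':=\nu+\Delta h\ge0$ on $\C$. Then there are independent points $w_1,\dots,w_m\in D(3R)$, with densities at most $N$, such that $\E\mu_\bw=\nu'*\varrho_{k^{-1/2}}$ and
\[
\frac{\E\log\rho^+_m(\bw)}{k^2}\ge\frac{\log\rho_m^+(\bz)}{k^2}+4\pi\int h\rd(\nu-\mu_0)-2\pi\|\nabla h\|^2-\frac{C\ell^2m}k-o(1).
\]
The error $o(1)$ is uniform.
\end{lemma}

\begin{proof}
Consider the functions that are continuous and subharmonic near the closure of $B(2R/r)$. They form a cone that contains the constants and is closed under maxima. Each has a $\nu'$-integral at least as large as its $\nu$-integral, since $h\ge0$. By Strassen's theorem \cite{Str}, \cite[Chapter XI]{Mey}, some Markov kernel carries $\nu$ to $\nu'$ and does not decrease any function of the cone. In the rescaled variables, we move the points independently: first by $\varrho_\ell$, then by this kernel, then by $\varrho_{k^{-1/2}}$.

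The expected increase of $N\sum_i|z_i-z_0|^2$ is $4k^2\int h\rd A+O(k\ell^2m)$. It is also at most $CNR^2m$, and $\eta^{1/3}NR^2m\le5\eta^{2/15}k^2$. Applying Lemma \ref{key} to one variable at a time gives
\[
\E\log(W_m(\bw)+\fe)\ge\log(W_m(\bz)+\fe)-4\pi k^2\int h\rd\mu_0-Ck\ell^2m-o(k^2).
\]
Let $\mathcal L(\nu)=\iint\log|x-y|\rd\nu\rd\nu$. Smoothing increases $\log|x-y|$, and the diagonal terms are $O(m\log N)=o(k^2)$. Hence
\[
\E\log\cD(\bw)-\log\cD(\bz)\ge k^2\big(\mathcal L(\nu')-\mathcal L(\nu)\big)-o(k^2).
\]
Finally, $\mathcal L(\nu')-\mathcal L(\nu)=4\pi\int h\rd\nu-2\pi\|\nabla h\|^2$.
\end{proof}

\subsection{The upper bound}

Take $m\le5NR^2$, $\bz\in D(R)^m$ and $\ell=k^{-1/2}$. Let $h$ maximize $4\pi\int h\rd(\nu-\mu_0)-2\pi\|\nabla h\|^2$ among nonnegative elements of $H_0^1(B(2R/r))$. This is an obstacle problem with bounded data \cite{KS}. Inside the disc, $\nu+\Delta h$ equals $\mu_0$ on $\{h>0\}$ and equals $\nu$ almost everywhere on $\{h=0\}$. On the boundary circle it is nonnegative. So Lemma \ref{sweep} applies. By Jensen's inequality,
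\[
\E\log\rho_m^+(\bw)\le\log\Big(N^m\int_{D(3R)^m}\rho_m^+\Big)\le Cm\log N=o(k^2).
\]
Let $f\ge0$ be supported in $B(R/r)$, with Lipschitz constant $O(1)$. Then $f/4\pi$ is a competitor for $h$, and $\int f\rd(\nu-\mu_\bz)=O(mk^{-3/2})=o(1)$. Thus, uniformly in $m$ and $\bz$,
\begin{equation}\label{point}
k^{-2}\log\rho_m^+(\bz)\le-\int f\rd(\mu_\bz-\mu_0)+\frac{\|\nabla f\|^2}{8\pi}+o(1).
\end{equation}

Apply Lemma \ref{apriori} with $m=\lceil k(\log1/r)^{-1/4}\rceil$. It gives an event $\Omega$ with $k^{-2}\log\P(\Omega^c)\to-\infty$ on which
\[
\av_{D(t)}|u|\le Ck(\log1/r)^{3/4},\qquad t\in\{r,R,2R\}.
\]
By \eqref{girko}, on $\Omega$ the disc $D(R)$ contains at most $5NR^2$ eigenvalues. We integrate \eqref{point} over the possible tuples of eigenvalues in $D(R)$ and sum over $m$. For $f\ge0$ as above, this gives
\begin{equation}\label{laplace}
k^{-2}\log\E\Big[\mathbf 1_\Omega\exp\Big(k^2\int f\rd(\mu_N-\mu_0)\Big)\Big]\le\frac{\|\nabla f\|^2}{8\pi}+o(1).
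\end{equation}

We now remove the sign condition. Define
\[
\chi(\zeta):=\frac{\av_{x\in B(R/r)}\log|\zeta-x|-\av_{x\in B(1)}\log|\zeta-x|}{\log(R/r)} .
\]
This function is nonnegative, is supported in $B(R/r)$ and has Lipschitz constant $o(1)$. It tends to $1$ locally uniformly, and $\|\nabla\chi\|^2=O(1/\log(R/r))$. Since $\log(R/r)=\frac\gamma{20}\log(1/r)$, on $\Omega$ we have
\[
\int\chi\rd(\mu_N-\mu_0)=\frac{\av_{D(R)}u-\av_{D(r)}u}{k\log(R/r)}=o(1).
\]
For fixed $f\in C_c^\infty$ of any sign, we apply \eqref{laplace} to $f+2\|f\|_\infty\chi\ge0$. It follows that \eqref{laplace} holds for $f$ itself.

Taking $f\ge\mathbf 1_{B(j)}$ for $j=1,2,\dots$ gives exponential tightness. The upper bound of Theorem \ref{main} now follows from Chebyshev's inequality \cite[Theorem 4.5.3]{DZ}. The level sets of $I$ are closed and have locally bounded mass, so they are compact.

\subsection{The lower bound}

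\emph{Step 1: reduction to smooth measures.} Let $\mu=\mu_0+\Delta h$ with $\nabla h\in L^2$. After mollifying $h$ and multiplying it by a constant slightly less than $1$, we may assume that $h$ is smooth, $\nabla h$ is bounded, and the density of $\mu$ is bounded away from zero. Subtract from $h$ its mean on $B(2t)\setminus B(t)$ and multiply by a standard cutoff at scale $t$. The new Laplacian is the cutoff times $\Delta h$, plus $O(1/t)$. By Poincar\'e's inequality on the annulus, the energy converges to $I(\mu)$ as $t\to\infty$. So we may assume that $h\in C_c^\infty$ and that $\mu$ has a positive density.

Fix $\sigma>0$ and test functions $f_1,\dots,f_J\in C_c^\infty$, which define a neighborhood of $\mu$. Choose $A\ge1$ such that they and $h$ are supported in $B(A)$. For large fixed $L$, let $\varphi\ge0$ be a smooth radial function with $\varphi=\|h\|_\infty+1$ on $B(A)$ and with support in $B(L)$. Taking for $\varphi$ a fixed profile in the variable $\log(|\zeta|/A)/\log(L/A)$, we have $\|\nabla\varphi\|+\|\varphi'/|\zeta|\|_\infty+\|\varphi''\|_\infty\to0$ as $L\to\infty$.

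\emph{Step 2: a cheap inward displacement.} Let $\zeta\mapsto\zeta+b(\zeta)$, with $b(\zeta)=a(|\zeta|)\zeta$, be the radially increasing map that carries $\mu_0$ to $\nu_0:=\mu_0-\Delta\varphi$. On radii, its inverse is $t\mapsto(t^2-2\pi t\varphi'(t))^{1/2}$. So $b$ is supported in $B(L)$, its Lipschitz constant is at most $1/4$ for large $L$, and $\|b\|_{L^2}\le C\|\nabla\varphi\|$. Let $T_\pm$ move each rescaled eigenvalue $\zeta_i$ to $\zeta_i\pm b(\zeta_i)$.

Let $E$ be the set of configurations with $\av_{D(2^jr)}|u|\le\sqrt k$ for all $j\ge0$ such that $2^jr\le c_0$. Lemma \ref{apriori} with $m=\lceil k^{1/3}\rceil$ gives $\P(E)\to1$. By \eqref{girko}, uniformly on $E$ we have $\mu_N\to\mu_0$ and $\sum_{|\zeta_i|>1}|\zeta_i|^{-2}\le Ck\log N$. We claim that
\begin{equation}\label{inward}
\P(T_+E)\ge\exp\big(-Ck^2\|\nabla\varphi\|^2-o(k^2)\big).
\end{equation}
Put $\omega(x,y)=(b(x)-b(y))/(x-y)$. By \eqref{WN},
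\[
\rho_N(\lambda)^2\le\rho_N(T_+\lambda)\rho_N(T_-\lambda)\exp\Big(2Kk\sum_i|b(\zeta_i)|^2-\sum_{i\ne j}\log|1-\omega(\zeta_i,\zeta_j)^2|\Big).
\]
On $E$, the first term in the exponent is at most $Ck^2\|b\|_{L^2}^2+o(k^2)$. The pairs inside $B(2L)$ contribute $k^2$ times
\[
-\iint_{B(2L)^2}\log|1-\omega^2|\rd\mu_0\rd\mu_0+o(1)=-2\int|x|^2\log(1-a^2)\rd\mu_0+o(1)\le C\|b\|^2_{L^2}+o(1).
\]
Here we used that the angular average of $\log|x-y|$ is $\log\max(|x|,|y|)$.

For $|y|\ge2L$, the function $x\mapsto\log|1-b(x)^2/(x-y)^2|$ has mean zero on each circle around $0$, by harmonicity. Its $C^2$ norm is $O_L(|y|^{-2})$. By \eqref{girko} its sum over the $\zeta_i$ is $O_L(\sqrt k|y|^{-2})$. So the remaining pairs contribute $O_L(k^{3/2}\log N)$.

We take square roots, integrate over $E$ and use the Cauchy--Schwarz inequality. The Jacobians of $T_\pm$ are $e^{O_L(k)}$, and $\P(T_-E)\le1$. This proves \eqref{inward}.

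\emph{Step 3: sweeping.} Consider the eigenvalues in $D(2Lr)$ on the event $T_+E$. By \eqref{inward}, there are $m=O_L(k)$ and a tuple $\bz\in D(2Lr)^m$ such that $\mu_\bz\to\nu_0$ on $B(2L)$ and
\[
\log\rho_m(\bz)\ge-Ck^2\|\nabla\varphi\|^2-o(k^2).
\]
Apply Lemma \ref{sweep} with a small fixed $\ell$ and with $g:=h+\varphi\ge0$ in place of $h$. On $B(L)$, the density of $\nu+\Delta g$ converges uniformly to that of $\mu+\nu_0*\varrho_\ell-\nu_0$, which is positive for small $\ell$. So the lemma is applicable. We have
\[
4\pi\int g\rd(\nu_0-\mu_0)-2\pi\|\nabla g\|^2=-I(\mu)+2\pi\|\nabla\varphi\|^2 .
\]
Given $\beta>0$, we can therefore take $L$ large and then $\ell$ small so that
\[
2\pi\|\nabla\varphi\|^2\le\beta,\qquad\E\log\rho_m^+(\bw)\ge-k^2(I(\mu)+\beta).
\]

Let $f_0:=4\pi(\varphi-h)$. Then $f_0\ge0$ everywhere and $f_0\ge4\pi$ on $B(A)$. Let $\mathcal T$ be the set of tuples in $D(R)^m$ with $|\int f_j\rd(\mu_\bw-\mu)|\le\beta$ for $0\le j\le J$. For small $\ell$, independence gives $\P(\bw\in\mathcal T)\to1$. Also $\log\rho_m^+\le o(k^2)$, by \eqref{point} with $f=0$. Jensen's inequality, conditionally on $\bw\in\mathcal T$, yields
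\[
\int_{\mathcal T}\rho_m\ge\exp\big(-k^2(I(\mu)+2\beta)\big).
\]
There are at most $N^m$ tuples of eigenvalues. So with probability at least $\exp(-k^2(I(\mu)+3\beta))$, one of them lies in $\mathcal T$.

\emph{Step 4: the other eigenvalues.} Suppose that, besides such a tuple, at least $\sigma k$ further eigenvalues lie in $D(Ar)$. Then $\int f_0\rd\mu_N\ge\int f_0\rd\mu-\beta+4\pi\sigma$. Since
\[
\int f_0\rd(\mu-\mu_0)-\frac{\|\nabla f_0\|^2}{8\pi}=I(\mu)-2\pi\|\nabla\varphi\|^2,
\]
the bound \eqref{laplace} shows that this has probability at most $\exp(-k^2(I(\mu)+4\pi\sigma-3\beta))$. For $\beta<\sigma$ this is negligible compared with the probability in Step 3. Hence, with probability at least $\exp(-k^2(I(\mu)+4\beta))$,
\[
\Big|\int f_j\rd(\mu_N-\mu)\Big|\le\beta+\sigma\|f_j\|_\infty,\qquad1\le j\le J.
\]
As $\sigma$ and $\beta$ are arbitrarily small, Theorem \ref{main} is proved. \qed

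\subsection{Proof of Corollary \ref{hole}}

Put $c_O=\frac2\pi\int w_O\rd A$. The set $\{\mu(O)=0\}$ is closed. Testing with functions in $C_c^\infty(O)$ that approximate $-4w_O$ shows that $I\ge c_O$ on it. This gives the upper bound.

Let $O'$ be a small neighborhood of $\overline O$, and extend $w_{O'}$ by zero. The measure $\mu_0+\Delta w_{O'}/\pi$ is nonnegative and vanishes on $O'$. Its energy $c_{O'}$ tends to $c_O$ as $O'$ shrinks. The set $\{\mu(\overline O)<\sigma\}$ is open. So for any $\sigma>0$, with probability at least $\exp(-k^2(c_O+o(1)))$, there are at most $\sigma k$ eigenvalues in $z_0+rO$.

It remains to remove them. Let $O\subset B(A)$, and let $S$ be the set of their indices. Shift each $\lambda_i$, $i\in S$, by an independent uniform point of the annulus $2Ar\le|z|\le3Ar$. The new configuration $\lambda'$ has no point in $z_0+rO$. By \eqref{WN}, the subharmonicity of $\log\cD$ and Jensen's inequality,
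\[
\rho_N(\lambda)\le e^{CA^2\sigma k^2}\,\E\rho_N(\lambda').
\]
Integrate over $\lambda$, using that the annulus has larger area than $rO$, and sum over the at most $(N+1)^{\sigma k}$ sets $S$. The hole probability is thus at least $\exp(-k^2(c_O+CA^2\sigma+o(1)))$. \qed

\section{Proof of Lemma \ref{key}}\label{sec3}

\subsection{Regular matrices}

For a square matrix $M$ of size at most $N$, let
\[
H_t:=(MM^*+t^2)^{-1},\qquad\wt H_t:=(M^*M+t^2)^{-1},\qquad\langle\cdot\rangle:=N^{-1}\tr .
\]
Put $\fm:=\sqrt{1-|z_0|^2}$ and $\eta_1:=\eta^8$. For a large constant $C_0$, call $M$ \emph{regular} if
\begin{equation}\label{reg}
\begin{gathered}
|t\langle\wt H_t\rangle-\fm|\le C_0t\quad(t=\eta,\eta_1),\qquad|2\eta_1^3\langle\wt H_{\eta_1}^2\rangle-\fm|\le C_0\eta_1^{1/2},\\
4\eta_1^3\eta^3\langle\wt H_{\eta_1}^2H_\eta^2\rangle\le1+C_0\eta^{1/3}.
\end{gathered}
\end{equation}
In \eqref{schur}, let $X^{(m)}$ be the lower right corner, of size $N-m+1$, of the block triangular matrix. Let $W_m^{\rm irr}$ be the part of the integral where $X^{(m)}-z_m$ is not regular.

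\begin{lemma}\label{irr}
For $m\le5NR^2$ we have $W_m^{\rm irr}\le e^{-N}\fe$ on $D(4R)^m$.
\end{lemma}

\begin{proof}
We use the following weak form of the one- and two-resolvent local laws for $M=X-z_0$; see \cite{AEK} and \cite[Theorem 5.2]{CES}. Let $a_t>0$ and $y_t$ solve $a=y(t+a)$ and $y^{-1}=(t+a)^2+|z_0|^2$. Let $\Gamma$ be the $2\times2$ matrix solving
\[
\Gamma=\mathsf M_t\begin{pmatrix}\Gamma_{22}&0\\1&\Gamma_{11}\end{pmatrix}\mathsf M_{t'},\qquad\mathsf M_t=\begin{pmatrix}ia_t&-z_0y_t\\-\bar z_0y_t&ia_t\end{pmatrix}.
\]
Then for $N^{-1/10}\le t,t'\le1$,
\[
\E\,t\langle\wt H_t\rangle=a_t+O(N^{-1/3}),\qquad\E\,tt'\langle\wt H_tH_{t'}\rangle=-\Gamma_{21}+O(N^{-1/3}).
\]
We have $a_t=\fm+O(t)$ and $y_t=1-t/(t+a_t)$. With primes denoting values at $t'$,
\[
\Gamma_{11}\pm\Gamma_{22}=\frac{-iz_0(ya'\pm ay')}{1-|z_0|^2yy'\pm aa'},\qquad\Gamma_{21}=-aa'-i\bar z_0(ya'\Gamma_{22}+ay'\Gamma_{11}).
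\]
Since $|z_0|^2y^2+a^2=y$, both denominators are at least $1-\sqrt{yy'}\ge c(t+t')$. Hence $\Gamma_{11}-\Gamma_{22}=O(1)$, and $-\Gamma_{21}=1+O(t+t')$.

The matrix $\wt H_t^2$ lies between the forward and backward difference quotients of $-\wt H_t$ with respect to $t^2$, and similarly for $H_t^2$. Take relative steps $\eta_1^{1/2}$ for the second quantity in \eqref{reg} and $\eta^{1/3}$ for the third. It follows that the expectations satisfy \eqref{reg} with $C_0/3$ in place of $C_0$.

The quantities in \eqref{reg} are $CN^{-1/2}\eta_1^{-3}$-Lipschitz in the Hilbert--Schmidt norm. By the logarithmic Sobolev inequality, they are within $\eta_1$ of their means on an event $\mathcal E$ with $\P(\mathcal E^c)\le C\exp(-cN^2\eta^{64})$. A perturbation of rank $m$ changes them by at most $Cm/(N\eta_1^2)$, and a shift by $4R$ changes them by at most $CR\eta_1^{-3}$. Both amounts are $o(\eta_1)$. So if $X^{(m)}-z_m$ is not regular, the full matrix in \eqref{schur} lies in $\mathcal E^c$, and it stays there when $\bz$ is replaced by any $\bw$.

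Let $G(\bz)$ be the integrand of \eqref{schur}, and let the $w_i$ be independent and uniform in the discs of radius $R$ around the $z_i$. By \eqref{semi}, $\log G(\bz)\le\E\log G(\bw)+KNR^2m$. Also $\E\log\cD(\bw)\ge-m^2\log(e/R)$. Jensen's inequality gives
\[
W^{\rm irr}_m(\bz)\le e^{KNR^2m+m^2\log(e/R)}(N/R^2)^m\,\P(\mathcal E^c).
\]
Since $R\le\eta^{40}$ and $\eta^{-100}\le N$, this is at most $e^{-N}\fe$.
\end{proof}

\subsection{Reduction to one eigenvalue}

By symmetry it suffices to treat the variable $z=z_m$. Fix $z_1,\dots,z_{m-1}$ and the variables $U,T,T'$ in the formula \eqref{schur} of order $m-1$. In this section and the next, $X$ denotes the remaining block, and $M:=X-z$. The block carries the weight $e^{-\psi(X)}\prod_{i<m}|\det(X-z_i)|^2$. By \eqref{semi}, the Levi form of $\psi$ is at most $KN\|\cdot\|_{\rm HS}^2$.

We compute the density of eigenvalues of $X$ at $z$ by applying the area formula to the equation $Mv=0$. In an affine chart for $v$, its Jacobian is $|\partial_z\det M|^2$. We then let the length of $v$ vary, against a radial weight. Define the polynomial
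\[
g(X,z):=\partial_z\det(X-z)\prod_{i<m}\frac{\det(X-z)-\det(X-z_i)}{z-z_i},
\]
and, for a function $G$ of $(X,v)$, the integral
\[
[G]:=\int G\,|g|^2\,e^{-\psi(X)-\|v\|^2-\|v\|^{-2}}\,\delta(Mv)\rd X\rd v .
\]
Up to a common constant, $W_m$ and $W_m^{\rm irr}$ are the integrals of $[1]$ and $[\irr]$ over $U,T,T'$. Here $\irr$ is the indicator that $M$ is not regular. Under $[\cdot]$, the length $\|v\|$ is independent of $(X,v/\|v\|)$, and $\|v\|^2+\|v\|^{-2}$ has bounded mean.

To integrate by parts, we replace $\delta(Mv)$ by a Gaussian of variance $s$ and let $s\to0$ at the end. Up to normalization the weight is then
\begin{equation}\label{F}
F=|g|^2e^{-\phi},\qquad\phi=\psi(X)+\|v\|^2+\|v\|^{-2}+\|Mv\|^2/s .
\end{equation}
It decays rapidly at infinity and at $v=0$. We will differentiate only in directions that preserve $Mv$, and in these directions the last term has zero Levi form. The Levi form of $\|v\|^2+\|v\|^{-2}$ is at most $(1+\|v\|^{-4})\|\cdot\|^2$.

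The key input is the following bound, proved in the next section, on
\[
q:=\eta^4\,\frac{v^*H_\eta^2v}{\|v\|^2}\in[0,1].
\]

\begin{lemma}\label{vec}
We have $\ [q]\le\dfrac\eta{2\fm}(1+C\eta^{1/3})[1]+e^{N/2}[\irr]$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{key}]
Let $x^a$ denote the complex coordinates of $(X,v)$, with summation over repeated indices. Let $V=\partial_z+V^a\partial_a$ be a smooth vector field of type $(1,0)$, and put $\Theta=V\log F+\partial_aV^a$. Integrating by parts twice,
\[
\partial_{\bar z}\partial_z\int F=\int F\big(|\Theta|^2+\overline V\Theta\big).
\]
Let $\phi_{V\overline V}$ be the Levi form of $\phi$ in the direction $V$. Off the zeros of $g$,
\[
\overline V\Theta=-\phi_{V\overline V}+(\overline VV^a)\,\partial_a\log F+\overline V(\partial_aV^a).
\]
We integrate the middle term by parts. One of the two resulting terms cancels the last term, and we obtain
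\begin{equation}\label{bochner}
\partial_{\bar z}\partial_z\int F\ge-\int F\big(\phi_{V\overline V}+\kappa\big),\qquad\kappa:=(\partial_{\bar b}V^a)(\partial_a\overline{V^b}).
\end{equation}
Here $\kappa$ is the trace of $\mathcal A^2$, where $\mathcal A$ is the antilinear part of the derivative of $(V^a)$.

Write $H=H_\eta$ and $\wt H=\wt H_\eta$, and choose
\[
V^X=\eta^2Hvv^*/\|v\|^2,\qquad V^v=M^*Hv .
\]
Then $V(Mv)=\eta^2Hv-v+MM^*Hv=0$. Also $\|V^X\|_{\rm HS}^2=q$ and $\|V^v\|\le\|v\|/\eta$, so
\[
\phi_{V\overline V}\le KNq+\eta^{-2}(\|v\|^2+\|v\|^{-2}).
\]
The quantity $\kappa$ is invariant under scaling of $v$, and we need it only where $Mv=0$. Let $\|v\|=1$ and $b=\eta^2Hv$, so that $\|b\|^2=q$. Differentiation gives
\[
\mathcal A(\dot X,\dot v)=\big(-HM\dot X^*bv^*+b\,\dot v^*(1-vv^*),\ \wt H\dot X^*b\big).
\]
The block $\dot X\mapsto-HM\dot X^*bv^*$ has square zero, because $Mv=0$. The two off-diagonal blocks compose to $\dot v\mapsto q\wt H(1-vv^*)\dot v$. Therefore
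\[
\kappa=2q\tr\big(\wt H(1-vv^*)\big)\le2q\tr\wt H .
\]
For regular $M$ we have $2\tr\wt H+KN\le2N\fm\eta^{-1}(1+C\eta)$, and $\tr\wt H\le N^2$ always. Thus, by Lemma \ref{vec},
\[
[\phi_{V\overline V}+\kappa]\le N(1+C\eta^{1/3})[1]+e^N[\irr].
\]

The inequality \eqref{bochner} remains true if $g$ is multiplied by $e^{\alpha z}$, for any $\alpha\in\C$. We let $s\to0$, integrate over $U,T,T'$ and use Lemma \ref{irr}. For $W:=W_m+\fe$ we get, in the sense of distributions on $D(4R)$,
\[
\partial_{\bar z}\partial_zW+\bar\alpha\,\partial_zW+\alpha\,\partial_{\bar z}W+|\alpha|^2W\ge-N(1+C\eta^{1/3})W .
\]
This is preserved by mollification. For the mollified function we may take $\alpha=-\partial_zW/W$ at each point, which gives $\partial_{\bar z}\partial_z\log W\ge-N(1+C\eta^{1/3})$. Since $W$ is continuous and positive, the lemma follows.
\end{proof}

\section{Proof of Lemma \ref{vec}}\label{sec4}

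We let $v$ diffuse among the approximate null vectors of $M$, at the smaller scale $\eta_1$, and adjust $X$ to keep $Mv$ fixed. In this section $z$ is fixed, and
\[
\tau:=\eta_1^2,\quad H:=H_{\eta_1},\quad\wt H:=\wt H_{\eta_1},\quad S:=\tau^2\wt H^2,\quad n:=\tr S,\quad Q:=\eta^4H_\eta^2 .
\]
For regular $M$, \eqref{reg} gives
\begin{equation}\label{traces}
\begin{gathered}
n=\tfrac12\fm N\eta_1(1+O(\eta^4)),\qquad\tr MSM^*\le\tau^2\tr\wt H\le Cn\eta_1^2,\\
\tr SQ\le n\,\frac\eta{2\fm}(1+C\eta^{1/3}).
\end{gathered}
\end{equation}

For each column $y$ of $S^{1/2}$, the direction $(\dot X,\dot v)=(-Myv^*/\|v\|,\ \|v\|y)$ preserves $Mv$. Let $\Sigma^{a\bar b}$ be the sum of the outer products of these directions:
\[
\Sigma^{v_l\bar v_{l'}}=\|v\|^2S_{ll'},\qquad\Sigma^{X_{ij}\bar v_l}=-(MS)_{il}\bar v_j,\qquad\Sigma^{X_{ij}\bar X_{i'j'}}=(MSM^*)_{ii'}\frac{\bar v_jv_{j'}}{\|v\|^2}.
\]
By \eqref{F}, $\Sigma^{a\bar b}\partial_a\partial_{\bar b}F\ge-\Sigma^{a\bar b}\phi_{a\bar b}F$. We multiply by $e^{\theta q}$, where $\theta:=N\eta_1\eta^2$, and integrate by parts twice. This gives
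\begin{equation}\label{vert}
0\le\big[\partial_a\partial_{\bar b}(e^{\theta q}\Sigma^{a\bar b})+e^{\theta q}\Sigma^{a\bar b}\phi_{a\bar b}\big].
\end{equation}
For regular $M$,
\[
\Sigma^{a\bar b}\phi_{a\bar b}\le KN\tr MSM^*+n(\|v\|^2+\|v\|^{-2})\le Cn^2\eta_1+n(\|v\|^2+\|v\|^{-2}).
\]
The first term in \eqref{vert} is invariant under scaling of $v$. We evaluate it at $\|v\|=1$ and $Mv=0$, where $Sv=v$. The field $\Sigma$ is linear in $S$, and $S=-\tau^2\partial_\tau\wt H$. So its divergences can be computed with $\wt H$ in place of $S$ and then differentiated in $\tau$.

{\bf 1.} \emph{No derivative falls on $e^{\theta q}$.} With $\wt H$ in place of $S$, the $v\bar v$ block contributes $\tr\wt H$ to $\partial_a\partial_{\bar b}\Sigma^{a\bar b}$. Each of the two mixed blocks contributes $-\tau(\tr\wt H)^2$, because $\partial_{X_{ij}}(M\wt H)_{ij}=\tau H_{ii}\wt H_{jj}$. In the last block $M\wt HM^*=1-\tau H$, and replacing $M$ by $M+xv^*$ adds $xx^*$ to $MM^*$. So this block contributes $\tau(\tr\wt H)^2$. The total is $\tr\wt H-\tau(\tr\wt H)^2$. Returning to $S$,
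\[
\partial_a\partial_{\bar b}\Sigma^{a\bar b}=n+\tau^2\tr\wt H\,\big(\tr\wt H-2\tau\tr\wt H^2\big).
\]
For regular $M$ the leading terms in the bracket cancel, by \eqref{reg}. The result is at most $Cn^2\eta^4$.

{\bf 2.} \emph{One derivative falls on $e^{\theta q}$.} Consider the vector $\partial_{\bar b}\Sigma^{a\bar b}$. With $\wt H$ in place of $S$, its $v$-component is $\wt Hv-(\tr H)v$. This is a multiple of $v$, and it does not act on $q$. Its $X$-component is $-MS$. Indeed, the $X\bar X$ block contributes nothing, since the first derivative of $MM^*$ in a direction $xv^*$ vanishes. The derivatives of $Q$ of order $j$ with respect to $X$ are $O(\eta^{-j})$ in operator norm, and $\|MS\|\le\eta_1$. So these terms are $O(\theta)e^{\theta q}$.

{\bf 3.} \emph{Both derivatives fall on $e^{\theta q}$.} The $v\bar v$ block of $\Sigma^{a\bar b}\partial_a\partial_{\bar b}q$ equals
\[
\tr S(Q-q)-2\operatorname{Re}v^*(Q-q)Sv=\tr SQ-nq .
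\]
For regular $M$ the other blocks are at most
\[
C\sum_y\big(\eta^{-1}\|My\|\|y\|+\eta^{-2}\|My\|^2\big)\le Cn\eta_1/\eta,
\]
by \eqref{traces} and the Cauchy--Schwarz inequality. Finally,
\[
\Sigma^{a\bar b}\partial_aq\,\partial_{\bar b}q\le C\big(\|S^{1/2}\|+\eta^{-1}\|MS^{1/2}\|\big)^2\le C .
\]

For regular $M$ we have $\theta\asymp n\eta^2$ and $\theta\ge\eta^{-2}$. We collect the terms and average over $\|v\|$. The integrand of \eqref{vert} is then at most
\[
e^{\theta q}\big(\theta(\tr SQ-nq)+C\theta n\eta^2\big).
\]
For other $M$ it is at most $N^Ce^\theta$. By \eqref{traces}, for $\bar q=\frac\eta{2\fm}(1+C\eta^{1/3})$ with $C$ large,
\[
\big[(q-\bar q)e^{\theta q}\big]\le N^Ce^\theta[\irr]\le e^{N/2}[\irr].
\]
Since $q-\bar q\le(q-\bar q)e^{\theta(q-\bar q)}$ pointwise, the lemma follows. \qed

\section{Proof of Lemma \ref{apriori}}

We now return to the original matrix $X$. Let $n=8C_1m$, where $C_1$ is a large integer constant. Let $Y=Y(z)$ consist of the last $N-n$ rows of $X-z$; almost surely it has full rank for almost every $z$. Let $\mathsf K=\mathsf K(z)$ be an $N\times n$ matrix whose columns are an orthonormal basis of $\ker Y$. Let $\mathsf F(z)$ consist of the first $n$ rows of $(X-z)\mathsf K$. Then
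\begin{equation}\label{split}
|\det(X-z)|^2=\det(YY^*)\,|\det\mathsf F(z)|^2 .
\end{equation}
We compare the first factor with its mean by exposing rows. Row martingales for log-determinants were used in \cite{TV}, and the comparison of a determinant with its second moment is the basis of \cite{HS}. The second factor is treated at $m$ points $z$ simultaneously.

The bound on marginal densities implies that, for a row $\xi$ of $\sqrt NX$, a fixed vector $b$ and a projection $P$ of rank $d$,
\begin{equation}\label{ball}
\E\|P(\xi+b)\|^{-2t}\le(C/d)^t,\qquad0\le t\le d/2 .
\end{equation}

\subsection{The first factor}

Fix $z\in D(c_0)$. Let $J\supset\{1,\dots,n\}$ be the set of rows not yet exposed, and replace these rows of $X-z$ by their means. Let $G_S$ be the Gram determinant of the rows of this matrix outside $S$. Adjoining a centered row with covariance $1/N$ to $N-s$ given rows multiplies their Gram determinant by $s/N$ on average. By multilinearity and independence,
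\[
Z_J:=\E\big[\det YY^*\,\big|\,\text{rows outside }J\big]=\sum_{\{1,\dots,n\}\subset S\subset J}\frac{|S|!}{n!\,N^{|S|-n}}\,G_S .
\]
When no row is exposed, $G_S=|z|^{2(N-|S|)}$, so
\begin{equation}\label{mean}
\E\det YY^*=\frac{N^{n+1}}{n!}\int_0^\infty x^n(|z|^2+x)^{N-n}e^{-Nx}\rd x=e^{N(|z|^2-1)+O(nL)}.
\end{equation}
For the upper bound here we use $x\le|z|^2+x$. For the lower bound we keep an interval of length $1/N$ at $x=1-|z|^2$.

Let $\pi(S)$ be the share of the term $S$ in $Z_J$. For $\pi(S)>0$, let $P_S$ be the projection, of rank $|S|$, onto the orthogonal complement of the rows outside $S$. Expose a row $j\in J$ with $j>n$, and write it as $N^{-1/2}(\xi+b)$. Then $Z_J$ is multiplied by
\[
\vartheta=\sum_{S\ni j}\frac{\pi(S)}{|S|}\|P_S(\xi+b)\|^2,\qquad\E\vartheta=1 .
\]
The matrix of this quadratic form has trace $\alpha=\sum_{S\ni j}\pi(S)\le1$. Its norm is at most $a_j:=\sum_{S\ni j}\pi(S)/|S|\le\alpha/n$. Since $\sum_ja_j\le1$, we can always choose the next row so that $a:=a_j\le2/|J|$.

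We claim that $\E\vartheta^{\pm m}\le e^{Cm^2a}$. The Hanson--Wright inequality \cite{Ada} and the sub-Gaussian bound for the linear term give
\[
\P(|\vartheta-1|>t)\le4e^{-c\min(t,t^2)/a}.
\]
We use $\log\vartheta\le\vartheta-1$ and, for $\vartheta\ge1/2$,
\[
-\log\vartheta\le1-\vartheta+\min(|\vartheta-1|,|\vartheta-1|^2).
\]
As $ma\le m/n$ is small, these give the claim, except for the contribution of $\vartheta<1/2$ to the negative moment. By convexity and \eqref{ball}, $\E\vartheta^{-2m}\le(C/\alpha)^{2m}$. So that contribution is at most $2e^{-c/a}(C/\alpha)^m$. This is at most $Ca$ if $C_1$ is large, because $1/a\ge n/\alpha$. The claim follows.

Multiplying over the rows gives $\E(\det YY^*/\E\det YY^*)^{\pm m}\le e^{Cm^2L}$. Put $D=D(t)$. By \eqref{mean}, Jensen's inequality in $z$ and Markov's inequality,
\begin{equation}\label{first}
\P\Big(\av_D\big|\log\det YY^*-N(|z|^2-1)\big|>CmL\Big)\le2e^{-m^2L}.
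\end{equation}

\subsection{The second factor}

Split vectors as $v=(v',v'')\in\C^n\oplus\C^{N-n}$, and write $Y=(X_{21},X_{22}-z)$. Let $\mathcal E$ be the event
\[
\|X\|_{\rm HS}^2\le CN,\qquad\det X_{21}^*X_{21}\ge e^{-CnL}.
\]
Exposing the columns of $X_{21}$ and using \eqref{ball} gives $\E\det(X_{21}^*X_{21})^{-n}\le C^{n^2}$. Hence $\P(\mathcal E^c)\le2e^{-m^2L}$. On $\mathcal E$ the singular values, in decreasing order, satisfy
\begin{equation}\label{sing}
s_j(X-z)\le C\sqrt{N/j},\qquad\prod_{j\le n}\max(1,s_j(X-z))\le e^{CnL},\qquad s_{n/2}(X_{21})\ge e^{-CL}.
\end{equation}
In particular $\log|\det\mathsf F|\le CnL$. It remains to bound the average of $\log|\det\mathsf F|$ from below.

We will use the following change of variables. Let $G$ be positively homogeneous of degree $-2n$, and let $\mathsf A$ be an isomorphism of $n$-dimensional complex Euclidean spaces. Then the averages over the unit spheres satisfy
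\begin{equation}\label{homog}
\av G(\mathsf Ax)=|\det\mathsf A|^{-2}\av G(x).
\end{equation}
Put $\omega(x)=\|x\|^{-2n}\min(\|x\|,\|x\|^{-1})$, so that $\int_{\C^n}\omega\le(C/n)^n$. By \eqref{homog} and \eqref{sing}, on $\mathcal E$,
\[
\av\omega(\mathsf Fx)\ge|\det\mathsf F|^{-2}\min\big(s_n(\mathsf F),s_1(\mathsf F)^{-1}\big)\ge e^{-CnL}|\det\mathsf F|^{-1}.
\]
Fix distinct $z_1,\dots,z_m\in D$. Condition on the last $N-n$ rows, which we may assume are compatible with $\mathcal E$. Let $v_j$ be independent uniform unit vectors in $\ker Y(z_j)$, and let $\mathsf V_j=(v_1,\dots,v_j)$. Each of the first $n$ rows of $X\mathsf V_m$ has density at most $(CN)^m/\det\mathsf V_m^*\mathsf V_m$. Integrating over these rows gives
\begin{equation}\label{neg}
\E\Big[\mathbf 1_{\mathcal E}\prod_j|\det\mathsf F(z_j)|^{-1}\Big]\le e^{CnmL}\,\E\det(\mathsf V_m^*\mathsf V_m)^{-n}.
\end{equation}

To bound the right side, let $\mathsf V_j''$ consist of the last $N-n$ rows of $\mathsf V_j$, and define
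\[
I_j:=\E\Big[\det(\mathsf V_j^*\mathsf V_j)^{-(n-m+j)}\det(\mathsf V_j''^*\mathsf V_j'')^{-(m-j)}\Big],\qquad I_0=1 .
\]
We claim that
\begin{equation}\label{rec}
I_j\le e^{CnL}\,I_{j-1}\prod_{i<j}|z_i-z_j|^{-2}.
\end{equation}
Fix $\mathsf V=\mathsf V_{j-1}$; by induction, $\mathsf V''$ almost surely has full rank. Let $P$ and $P''$ be the projections onto the orthogonal complements of the ranges of $\mathsf V$ and $\mathsf V''$. Evaluate $Y$ and $\mathsf K$ at $z_j$. The vector $v=v_j$ contributes the factor
\[
\|Pv\|^{-2(n-m+j)}\|P''v''\|^{-2(m-j)},
\]
which depends only on $Pv$. By \eqref{homog}, its mean is
\[
\det(\mathsf K^*P\mathsf K)^{-1}\,\E\|P''x''\|^{-2(m-j)},
\]
where $x$ is a uniform unit vector in $P\ker Y$.

For the determinant, note that $Y=Y(1-\mathsf K\mathsf K^*)$ and $Y\mathsf V=\mathsf V''\diag(z_i-z_j)_{i<j}$. With \eqref{sing}, this gives
\[
\det(\mathsf K^*P\mathsf K)=\frac{\det\mathsf V^*(1-\mathsf K\mathsf K^*)\mathsf V}{\det\mathsf V^*\mathsf V}\ge e^{-CnL}\,\frac{\det\mathsf V''^*\mathsf V''}{\det\mathsf V^*\mathsf V}\prod_{i<j}|z_i-z_j|^2 .
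\]
In particular $P$ is injective on $\ker Y$.

For the expectation, consider the vectors $v\in\ker Y$ with three properties: $v'$ lies in the span of the top $n/2$ right singular vectors of $X_{21}$; $v''$ is orthogonal to the top $n/8$ right singular vectors of $X_{22}-z_j$; and $v''$ is orthogonal to the range of $\mathsf V''$. They form a space of dimension at least $n/4$. From $X_{21}v'=-(X_{22}-z_j)v''$ and \eqref{sing}, they satisfy
\[
\|P''v''\|=\|v''\|\ge e^{-CL}\|v\|\ge e^{-CL}\|Pv\| .
\]
So the map $x\mapsto P''x''$ on $P\ker Y$ has at least $n/4$ singular values above $e^{-CL}$. As $m\le n/8$, we get $\E\|P''x''\|^{-2(m-j)}\le e^{CmL}$. This proves \eqref{rec}.

By \eqref{neg} and \eqref{rec},
\[
\E\Big[\mathbf 1_{\mathcal E}\,\cD(\bz)\prod_j|\det\mathsf F(z_j)|^{-1}\Big]\le e^{Cm^2L}.
\]
Now let the $z_j$ be independent and uniform in $D$. The mean of $\log\cD(\bz)$ is at least $-Cm^2L$, because $t\ge\sqrt{m/N}$. Jensen's inequality in $\bz$ yields
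\[
\E\Big[\mathbf 1_{\mathcal E}\exp\big(-m\av_D\log|\det\mathsf F|\big)\Big]\le e^{Cm^2L}.
\]
We combine Markov's inequality with the upper bound on $\log|\det\mathsf F|$. It follows that $\av_D\big|\log|\det\mathsf F|\big|\le CmL$ outside an event of probability $3e^{-m^2L}$. Together with \eqref{split} and \eqref{first}, this proves Lemma \ref{apriori}. \qed

\end{document}
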